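\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\Leb{\mathscr L}
\def\XX{\boldsymbol X}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\inte}{int}

\title[Sharp thresholds for uniqueness of integral curves]{Sharp thresholds for almost everywhere uniqueness of integral curves of divergence-free Sobolev vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

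\begin{document}

\begin{abstract}
For $d\geq2$ we construct a continuous divergence-free vector field in $C([0,1];W^{1,d}(\T^d;\R^d))$ whose integral curves join every point of $\T^d$ to every other point. For the same field, any two probability densities are joined by a nonnegative solution of the continuity equation in $C([0,1];L^1)$. The gradient can be taken in any rearrangement invariant space not contained in the Lorentz space $L^{d,1}$, which is optimal. For autonomous fields in dimension $d\geq3$ we prove that the exact threshold for almost everywhere uniqueness is $L^{d-1,1}$. Finally, we characterize the moduli of continuity that restore uniqueness in $W^{1,d}$.
\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Sobolev vector fields, integral curves, continuity equation, Lorentz spaces.

\medskip\noindent
{\sc MSC (2020): 34A12 - 35A02 - 35Q49 - 46E30.}

\section{Introduction}

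This paper is about the integral curves of a divergence-free vector field $u:[0,1]\times\T^d\to\R^d$, where $\T^d=\R^d/\Z^d$, and about the nonnegative distributional solutions of
\begin{equation}\label{eq_continuity}
\partial_t\rho+\diver(\rho u)=0 .
\end{equation}
If $u$ is Lipschitz, exactly one integral curve leaves each point, and the solutions of \eqref{eq_continuity} are carried by these curves. For Sobolev fields one has to distinguish between individual curves and flows.

\begin{definition}
An \emph{integral curve} of a Borel map $u:[0,1]\times\T^d\to\R^d$ is a curve $\gamma\in AC([0,1];\T^d)$ with $\gamma'(t)=u(t,\gamma(t))$ for a.e. $t$. We say that it \emph{starts} at $\gamma(0)$ and \emph{joins} $\gamma(0)$ to $\gamma(1)$. A \emph{regular Lagrangian flow} of $u$ is a Borel map $\XX$ such that $\XX(\cdot,x)$ is an integral curve starting at $x$ for a.e. $x$, and $\XX(t,\cdot)_\#\Leb^d\leq C\Leb^d$ for some $C$ and all $t$.
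\end{definition}

A field in $L^1((0,1);W^{1,1})$ with bounded divergence has a unique regular Lagrangian flow, which preserves $\Leb^d$ if $\diver u=0$ \cite{DL,Amb}. Whether a.e. point is the starting point of only one integral curve depends on the integrability of $Du$. For the representative that is continuous in space, Caravenna and Crippa \cite{CC} proved that it is so when $u\in C([0,1];W^{1,p})$ with $p>d$. Bru\`e, Colombo and De Lellis \cite[Corollary 10.1]{BCDL} weakened the assumption to
\begin{equation}\label{eq_BCDL}
Du\in L^1((0,1);L^{d,1}(\T^d)),\qquad\text{where}\quad \|f\|_{L^{m,1}}:=\int_0^\infty\Leb^d(\{|f|>\lambda\})^{1/m}\,d\lambda .
\end{equation}

For $p<d$ uniqueness fails. This was shown on a set of positive measure in \cite{BCDL}, with the convex integration method of Modena and Sz\'ekelyhidi \cite{MS}. Given $N$, $p<d$ and $s<\infty$, Pitcho and Sorella \cite{PS} then found a divergence-free field in $C([0,1];W^{1,p}\cap L^s)$ all of whose Borel representatives have at least $N$ integral curves starting at a.e. point. Kumar \cite{Kum} gave an explicit H\"older continuous example, again for $p<d$, with at least two curves starting at a.e. point. Bru\`e, Colombo and Kumar \cite{BCK} developed his construction into a sharp non-uniqueness theorem for \eqref{eq_continuity}.

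Recently Colombo and Sorella \cite{CS} and Huysmans \cite{Huy} proved uniqueness for \eqref{eq_continuity} in the whole range of exponents complementary to that of \cite{BCK}, with one exception: fields in $W^{1,d}$ and densities in $L^1$. Huysmans conjectures non-uniqueness in this case \cite[Conjecture 1.4]{Huy}. It is stated in \cite[Remark 1.2]{CS} that the method of \cite{BCK} can be adapted to give two solutions in $L^\infty_tL^1_x$ for a field with $Du\in L^\infty_tL^{d,s}_x$, for any $s>1$.

Our first theorem shows that \eqref{eq_BCDL} cannot be weakened at all within the following class of spaces. We write $f^*$ for the decreasing rearrangement of $|f|$.

\begin{definition}
A Banach space $E$ with continuous inclusions $L^\infty(\T^d)\subset E\subset L^1(\T^d)$ is \emph{rearrangement invariant} if $f\in E$ and $h^*\leq f^*$ imply $h\in E$ and $\|h\|_E\leq\|f\|_E$.
\end{definition}

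\begin{theorem}\label{t_main}
Let $d\geq2$ and let $E\not\subset L^{d,1}(\T^d)$ be rearrangement invariant. There is a divergence-free $u\in C([0,1]\times\T^d;\R^d)$ with $Du\in C([0,1];E)$ such that:
\begin{itemize}
\item[(i)] for all $x,y\in\T^d$, some integral curve of $u$ joins $x$ to $y$;
\item[(ii)] if $v$ is Borel and $v=u$ $\Leb^{d+1}$-a.e., then for $\Leb^{2d}$-a.e. $(x,y)$ some integral curve of $v$ joins $x$ to $y$. In particular, a continuum of integral curves of $v$ start at a.e. point.
\end{itemize}
\end{theorem}

The choice $E=L^d$ gives the theorem of \cite{PS} with $p=d$, $s=\infty$ and a continuum in place of $N$. One may also take $E=L^{d,s}$ with $s>1$, or the Orlicz space $L^d\log^{d-1}L$. Together with \eqref{eq_BCDL}, the theorem says that almost everywhere uniqueness holds for all continuous divergence-free fields with $Du\in C([0,1];E)$ \emph{if and only if} $E\subset L^{d,1}$. The continuity equation is just as underdetermined.

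\begin{theorem}\label{t_pde}
The field in Theorem \ref{t_main} can be chosen to vanish at $t=0$ and $t=1$ and to have the following property. For all probability densities $\rho_0,\rho_1\in L^1(\T^d)$ there is a nonnegative solution $\rho\in C([0,1];L^1(\T^d))$ of \eqref{eq_continuity} with $\rho(0,\cdot)=\rho_0$ and $\rho(1,\cdot)=\rho_1$.
\end{theorem}

This proves Huysmans' conjecture, which asks for a divergence-free $u\in C([0,3];W^{1,d})$ and a nonzero solution $\rho\geq-1$ in $C([0,3];L^1)$ supported in $1\leq t\leq2$. Indeed, join $\rho_0\equiv1$ to a nonconstant $\rho_1$, come back by time reversal, rescale time to $[1,2]$, subtract $1$ from the density, and extend by zero.

For autonomous fields, counterexamples are known when $p<d-1$, by Giri and Sorella \cite{GS} and by Kumar \cite{Kum}, while the uniqueness results above require $Du\in L^{d,1}$. We close the gap between the two. A Borel representative of $u$ is called \emph{precise} if $u(x)=\lim_{r\to0}\fint_{B_r(x)}u$ whenever this limit exists. A continuous field is precise.

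\begin{theorem}\label{t_aut}
Let $d\geq3$.
\begin{itemize}
\item[(i)] Let $u\in W^{1,1}(\T^d;\R^d)$ be a precise representative with $\diver u\in L^\infty$ and $Du\in L^{d-1,1}$. Then exactly one integral curve of $u$ starts at a.e. point.
\item[(ii)] Let $E\not\subset L^{d-1,1}(\T^d)$ be rearrangement invariant. There is a divergence-free $U\in C(\T^d;\R^d)$ with $DU\in E$ which has a continuum of integral curves starting at every point. Every Borel representative of $U$ has a continuum of integral curves starting at a.e. point.
\end{itemize}
\end{theorem}

Thus almost everywhere uniqueness holds for autonomous fields in $W^{1,p}$ exactly when $p>d-1$. The fields in (i) need not be continuous or bounded, and they may vanish.

Kumar's fields are H\"older continuous, and one may ask for the same in Theorem \ref{t_main}. This is impossible already for $E=L^d$. For an increasing homeomorphism $\omega$ of $[0,\infty)$, set $[f]_\omega:=\sup_{x\neq y}|f(x)-f(y)|/\omega(|x-y|)$ and consider the condition
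\begin{equation}\label{eq_osgood}
\int_{0^+}\frac{dr}{r\,|\log\omega^{-1}(r)|^{1-1/d}}=\infty .
\end{equation}

\begin{theorem}\label{t_mod}
Let $d\geq2$.
\begin{itemize}
\item[(i)] Assume \eqref{eq_osgood}. If $u\in L^1((0,1);W^{1,d})$ has bounded divergence and $\int_0^1[u(t,\cdot)]_\omega\,dt<\infty$, then exactly one integral curve of $u$ starts at a.e. point.
\item[(ii)] If \eqref{eq_osgood} fails, there is a continuous divergence-free $u\in C([0,1];W^{1,d})$ with $\sup_t[u(t,\cdot)]_\omega<\infty$ which has at least two integral curves starting at a.e. point.
\end{itemize}
\end{theorem}

All H\"older moduli satisfy \eqref{eq_osgood}, and $\exp(-|\log r|^\theta)$ does so exactly when $\theta\geq1-1/d$. Part (ii) concerns only the continuous representative. Without Sobolev regularity the threshold is the classical Osgood condition, as shown by Colombo and Kumar \cite{CK}.

To prove Theorems \ref{t_main} and \ref{t_pde} we iterate on a random curve whose endpoints are independent and uniformly distributed. At each step the curve solves the ODE outside finitely many time intervals, on which the field vanishes. We fill part of each interval with a field that translates many small balls, as in \cite{BCDL,Kum}. As in \cite{BCK}, only a small fraction of the mass is concentrated at any given time, and this makes the densities converge in $L^1$. Translating the balls costs arbitrarily little in $E$. This is a divergence-free version of the fact that $L^{d,1}$ is the largest rearrangement invariant space of gradients that forces boundedness \cite{CP}.

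The uniqueness statements follow \cite{CC,BCDL} in comparing an arbitrary curve with the regular Lagrangian flow. In Theorem \ref{t_aut}(i) one would like to use a space coordinate as time, but along an integral curve of a discontinuous field this coordinate need not be monotone. We use instead a Lipschitz function that can increase along integral curves only inside an exceptional set, and we show that it maps this set to a set of small length.

\section{Preliminary lemmas}

We identify functions and sets on $\T^d$ with their periodic lifts to $\R^d$. Unless otherwise stated, $C$ is a constant depending only on $d$. We write $f_B$ for the average of $f$ on $B$, and $M$ for the Hardy--Littlewood maximal operator.

\subsection{Rearrangements}
Until the end of Section \ref{s_main} we fix a nonincreasing $\phi:(0,1)\to[0,\infty)$ with
\begin{equation}\label{eq_phi}
\int_0^1\phi(s)\,s^{1/d-1}\,ds=\infty .
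\end{equation}
Since $\|f\|_{L^{d,1}}=\frac1d\int_0^1f^*(s)s^{1/d-1}ds$, we may take $\phi=f^*$ for any $f\in E\setminus L^{d,1}$. For a function $h$ on $\T^d$ and $\eps>0$ we write
\[
h\preceq\eps\phi\qquad\text{if}\qquad\Leb^d(\{|h|>\lambda\})\leq\Leb^1(\{\eps\phi>\lambda\})\quad\text{for all }\lambda>0 .
\]
When $\phi=f^*$ with $f\in E$, this implies $\|h\|_E\leq\eps\|f\|_E$.

\subsection{Building blocks}
Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. For $\xi\in\R^d$ let
\begin{equation}\label{eq_V}
V_\xi(x):=\frac1{d-1}\diver\big[\chi(x)(\xi\otimes x-x\otimes\xi)\big].
\end{equation}
The matrix is skew-symmetric, so $\diver V_\xi=0$. Moreover $V_\xi$ is supported in $B_1$, equals $\xi$ on $\overline B_{1/2}$, and satisfies $|V_\xi|+|DV_\xi|\leq C|\xi|$. In particular, at each point at most one of the fields $V_\xi(2^k\cdot)$, $k\in\Z$, has nonzero gradient.

Fix also a smooth nondecreasing $\vartheta:\R\to[0,1]$ which equals $0$ near $0$ and $1$ near $1$. For an interval $J=[a,b]$ set $\vartheta_J(t):=\vartheta((t-a)/(b-a))$.

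\begin{lemma}\label{l_blocks}
Let $J$ be a compact interval and $\eps,R>0$. Let $z_j,\xi_j\in\R^d$, $1\leq j\leq N$, be such that
\begin{equation}\label{eq_nocollision}
z_1+\tau\xi_1,\dots,z_N+\tau\xi_N\ \text{ are distinct in $\T^d$ for every }\tau\in[0,1],
\end{equation}
and set $c_j(t):=z_j+\vartheta_J(t)\xi_j$. There are $r\in(0,R)$ and a divergence-free $w\in C_c^\infty(\inte J\times\T^d;\R^d)$ such that, for every $t\in J$:
\begin{itemize}
\item[(i)] $w(t,\cdot)=c_j'(t)$ on $B_r(c_j(t))$, and $w(t,\cdot)=0$ outside $\bigcup_jB_R(c_j(t))$;
\item[(ii)] $|w(t,\cdot)|\leq C|J|^{-1}\max_j|\xi_j|$;
\item[(iii)] $|D_{t,x}w(t,\cdot)|\preceq\eps\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s(\varrho):=N\Leb^d(B_\varrho)$. By \eqref{eq_nocollision} and compactness there is $k_0\geq2$ such that $2^{-k_0}<R$, $s(2^{-k_0})<1$, and the balls $B_{2^{-k_0}}(c_j(t))$ are disjoint in $\T^d$ for every $t$. For $k\geq k_0$ put $\phi_k:=\phi(s(2^{-k}))$. The integral in \eqref{eq_phi} over $[s(2^{-k-1}),s(2^{-k})]$ is at most $CN^{1/d}2^{-k}\phi_{k+1}$. Hence
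\[
S:=\sum_{k=k_0}^{k_1}2^{-k}\phi_k\to\infty\qquad\text{as }k_1\to\infty .
\]
For $k_1$ large we define
\[
W_\xi(x):=\frac1S\sum_{k=k_0}^{k_1}2^{-k}\phi_kV_\xi(2^kx),\qquad w(t,x):=\vartheta_J'(t)\sum_{j=1}^NW_{\xi_j}(x-c_j(t)),
\]
and extend $w$ periodically in $x$. Since $W_\xi$ is a convex combination of the fields $V_\xi(2^k\cdot)$, we have $\diver w=0$, and (i) and (ii) hold with $r=2^{-k_1-1}$.

Let $0<|x|<2^{-k_0}$. Only indices with $|x|<2^{-k}$ contribute to $W_\xi(x)$, and for them $\phi_k\leq\phi(s(|x|))$. At most one of them contributes to $DW_\xi(x)$. Therefore
\[
|W_\xi(x)|+|DW_\xi(x)|\leq C|\xi|S^{-1}\phi(s(|x|)).
\]
It follows that $|D_{t,x}w(t,x)|\leq AS^{-1}\phi(s(|x-c_j(t)|))$ on the $j$-th ball, where $A$ depends only on $d$, $|J|$ and $\max_j|\xi_j|$. By the definition of $s$,
\[
N\Leb^d(\{x\in B_{2^{-k_0}}:\phi(s(|x|))>\lambda\})\leq\Leb^1(\{\phi>\lambda\}).
\]
Thus (iii) holds as soon as $S\geq A/\eps$.
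\end{proof}

\section{Iteration scheme}

\subsection{Choice of the parameters}
For $q\geq0$ we set
\[
K_q:=2^q,\qquad \ell_q:=\prod_{i=1}^q\frac1{2K_i+1},\qquad \delta_q:=5\sqrt d\;2^{-q}\ell_{q+1},
\]
so that $\ell_0=1$ and $\delta_0=\sqrt d$. The \emph{gaps of order $q$} are disjoint closed intervals of length $\ell_q$, defined recursively. The only gap of order $0$ is $[0,1]$. With $K=K_{q+1}$, each gap of order $q$ is cut into $2K+1$ consecutive closed intervals of equal length,
\begin{equation}\label{eq_split}
I_0,\ J_1,\ I_1,\ J_2,\ \dots,\ J_K,\ I_K,
\end{equation}
and the intervals $I_k$ are the gaps of order $q+1$. The union $G_q$ of the gaps of order $q$ has measure at most $(3/5)^q$.

Let $(\Omega,\PP)$ be the product probability space with independent coordinates $Z_0,Z_1$ and $\kappa_q,\zeta_q$, $q\geq1$. Here $Z_0,Z_1$ are uniform in $[0,1)^d$, $\kappa_q$ is uniform in $\{1,\dots,K_q\}$, and $\zeta_q$ is uniform in $B_1$. Let $\mathcal F_q$ be the $\sigma$-algebra generated by $Z_0,Z_1$ and by $\kappa_i,\zeta_i$ for $i\leq q$. Our random curves take values in $\R^d$, and their laws are always projected to $\T^d$.

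\subsection{The inductive proposition}

\begin{definition}
A \emph{stage of order $q$} consists of a smooth divergence-free field $u_q$ on $[0,1]\times\T^d$ which vanishes for $t\in G_q$, and of an $\mathcal F_q$-measurable random Lipschitz curve $Y_q:[0,1]\to\R^d$, such that:
\begin{itemize}
\item[(S1)] $Y_q(0)=Z_0$, $Y_q(1)=Z_1$, and $Y_q'(t)=u_q(t,Y_q(t))$ for $t\notin G_q$;
\item[(S2)] on each gap $[t^-,t^+]$ of order $q$, $Y_q$ is affine and $|Y_q(t^+)-Y_q(t^-)|\leq\delta_q$;
\item[(S3)] for $t\notin\inte G_q$, the law of $Y_q(t)$ is absolutely continuous.
\end{itemize}
We require (S1) and (S2) at every point of $\Omega$.
\end{definition}

A \emph{weight} is a bounded $\mathcal F_0$-measurable function $F\geq0$. Given a stage and a weight, let $\rho_q^F(t)$ be the density of $Y_q(t)_\#(F\PP)$ for $t\notin\inte G_q$, and extend $\rho^F_q$ affinely in $t$ across each gap. Between two gaps $\rho_q^F$ is transported by the smooth flow of $u_q$. Hence $\rho_q^F\in C([0,1];L^1(\T^d))$.

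\begin{prop}\label{p_inductive}
For every stage $(u_q,Y_q)$ of order $q$ there is a stage $(u_{q+1},Y_{q+1})$ of order $q+1$ such that:
\begin{itemize}
\item[(a)] $w_{q+1}:=u_{q+1}-u_q$ is compactly supported in $\inte G_q\times\T^d$, and for every $t$
\[
|w_{q+1}(t,\cdot)|\leq C2^{-q},\qquad |D_{t,x}w_{q+1}(t,\cdot)|\preceq2^{-q}\phi;
\]
\item[(b)] $Y_{q+1}(t)=Y_q(t)$ for $t\notin\inte G_q$;
\item[(c)] $\sup_t\|\rho^F_{q+1}(t)-\rho_q^F(t)\|_{L^1}\leq2^{2-q}\|F\|_{L^\infty}$ for every weight $F$.
\end{itemize}
\end{prop}

\subsection{Definition of the perturbation}
Outside $\inte G_q$ nothing is changed. Fix a gap $[t^-,t^+]$ of order $q$, divided as in \eqref{eq_split}, and abbreviate
\[
Y^\pm:=Y_q(t^\pm),\qquad K:=K_{q+1},\qquad\kappa:=\kappa_{q+1},\qquad\zeta:=\zeta_{q+1},\qquad\sigma:=\delta_{q+1}/3 .
\]

We first discretize the displacement. By (S1) and (S2) the range of $(Y^-,Y^+)$ is bounded in $\R^{2d}$. Cover it by finitely many disjoint half-open cubes of diameter less than $\sigma/2$, each of which meets it, and pick a point $(z_j,z_j+\xi_j)$ of the range in each cube. Then $|\xi_j|\leq\delta_q$. Condition \eqref{eq_nocollision} fails only if, for some $i\neq j$, the point $z_i-z_j$ lies on the segment from $0$ to $\xi_j-\xi_i$ modulo $\Z^d$. Segments are negligible because $d\geq2$. We can therefore ensure \eqref{eq_nocollision} by moving each $z_j$ by less than $\sigma/2$, keeping $\xi_j$ fixed. The index $\iota$ of the cube containing $(Y^-,Y^+)$ is $\mathcal F_q$-measurable, and
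\begin{equation}\label{eq_discrete}
|Y^--z_\iota|\leq\sigma,\qquad|Y^+-z_\iota-\xi_\iota|\leq\sigma .
\end{equation}

Next we clear the region in which the perturbation will act. Let $T\subset\T^d$ be the closed $R$-neighbourhood of the union of the segments $[z_j,z_j+\xi_j]$. This union is compact and negligible. By (S3) we can fix $R\in(0,\sigma)$ so small that $T$ contains no ball of radius $\sigma$ and
\begin{equation}\label{eq_tube}
\PP(Y^-\in T)\leq1/K,\qquad\PP(Y^+\in T)\leq1/K .
\end{equation}
Let $(h_i)_{i\geq0}$ be dense in $B_\sigma$, with $h_0=0$. Set $\tilde Y^\pm:=Y^\pm+h_i$, where $i$ is the first index for which $Y^\pm+h_i\notin T$. Such an index exists because $T$ is closed. Then $\tilde Y^\pm\notin T$, $|\tilde Y^\pm-Y^\pm|\leq\sigma$, and $\tilde Y^\pm=Y^\pm$ unless $Y^\pm\in T$. Since only countably many translations are used, $\tilde Y^\pm$ have absolutely continuous laws.

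Finally we apply Lemma \ref{l_blocks} on $J_1$, with this $R$ and with $\eps=2^{-q}$, and obtain a radius $r<\sigma$ and a field $w$. We let $w_{q+1}$ be the time translate of $w$ on each $J_k$, and zero on each $I_k$. For $t\in J_k$ we set
\begin{equation}\label{eq_newcurve}
Y_{q+1}(t):=\begin{cases}
\tilde Y^-&\text{if }k<\kappa,\\
z_\iota+\vartheta_{J_k}(t)\,\xi_\iota+r\zeta&\text{if }k=\kappa,\\
\tilde Y^+&\text{if }k>\kappa.
\end{cases}
\end{equation}
We keep $Y_{q+1}(t^\pm)=Y^\pm$ and interpolate affinely on each $I_k$. In words, a particle waits outside $T$, travels during the randomly chosen interval $J_\kappa$, and then waits again.

\section{Proof of Proposition \ref{p_inductive}}

Property (b) holds by construction. Property (a) follows from Lemma \ref{l_blocks}, because $|\xi_j|/|J_k|\leq\delta_q/\ell_{q+1}=5\sqrt d\,2^{-q}$. For the remaining claims we work in the gap fixed above.

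\subsection{The new pair is a stage}
The curve $Y_{q+1}$ is $\mathcal F_{q+1}$-measurable. On the gap $u_q=0$, so $u_{q+1}=w_{q+1}$ there, and $u_{q+1}$ vanishes on the intervals $I_k$. On $J_k$ all three curves in \eqref{eq_newcurve} solve the ODE for $w_{q+1}$, by Lemma \ref{l_blocks}(i) and because $\tilde Y^\pm\notin T$. This gives (S1).

The values of $Y_{q+1}$ at the two endpoints of $I_k$ both belong to
\[
\{Y^-,\ \tilde Y^-,\ z_\iota+r\zeta\}\quad\text{if }k<\kappa,\qquad\{Y^+,\ \tilde Y^+,\ z_\iota+\xi_\iota+r\zeta\}\quad\text{if }k\geq\kappa .
\]
By \eqref{eq_discrete} both sets have diameter at most $3\sigma=\delta_{q+1}$, which gives (S2).

For $t\in J_k$, the variable $Y_{q+1}(t)$ always agrees with one of the finitely many variables $\tilde Y^\pm$ and $z_j+\vartheta_{J_k}(t)\xi_j+r\zeta$. Each has an absolutely continuous law, and (S3) follows.

\subsection{Estimate on $\|\rho^F_{q+1}-\rho^F_q\|_{L^1}$}
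We may assume $F\leq1$. Let $t\in J_k$, and let $\hat Y$ be equal to $Y^+$ if $\kappa\leq k$ and to $Y^-$ otherwise. Since $\kappa$ is independent of $(F,Y^-,Y^+)$, the measure $\hat Y_\#(F\PP)$ has density
\[
\hat\rho=\Big(1-\frac kK\Big)\rho_q^F(t^-)+\frac kK\,\rho_q^F(t^+).
\]
We have $Y_{q+1}(t)=\hat Y$ unless $\kappa=k$, $Y^-\in T$ or $Y^+\in T$. By \eqref{eq_tube} these events have total probability at most $3/K$, so $\|\rho^F_{q+1}(t)-\hat\rho\|_{L^1}\leq6/K$. Moreover $(t-t^-)/(t^+-t^-)$ lies in $[\frac{2k-1}{2K+1},\frac{2k}{2K+1}]$, hence within $1/K$ of $k/K$. Thus $\|\rho_q^F(t)-\hat\rho\|_{L^1}\leq2/K$, and
\[
\|\rho_{q+1}^F(t)-\rho_q^F(t)\|_{L^1}\leq8/K=2^{2-q}.
\]
The difference $\rho^F_{q+1}-\rho^F_q$ vanishes at $t^\pm$ and is affine on each $I_k$. The bound therefore holds on the whole gap, which proves (c). \qed

\section{Proof of main results}\label{s_main}

Take $\phi=f^*$ with $f\in E\setminus L^{d,1}$. The pair $u_0=0$, $Y_0(t)=(1-t)Z_0+tZ_1$ is a stage of order $0$, and Proposition \ref{p_inductive} produces stages of all orders. By (a), the series $u:=\sum_{q\geq1}w_q$ converges uniformly and $\sum_qDw_q$ converges in $C([0,1];E)$. So $u$ is continuous and divergence-free, vanishes at $t=0$ and $t=1$, and $Du\in C([0,1];E)$.

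By (S1) and (S2), for a.e. $t$,
\begin{equation}\label{eq_defect}
|Y_q'(t)-u_q(t,Y_q(t))|\leq\delta_q/\ell_q\leq C2^{-q}.
\end{equation}
The curves $Y_q$ are therefore $C$-Lipschitz, and (b) gives $|Y_{q+1}-Y_q|\leq C\ell_q$. Let $Y$ be their uniform limit. Passing to the limit in the integrated form of \eqref{eq_defect}, we find that, at every point of $\Omega$,
\begin{equation}\label{eq_limit}
Y\text{ is an integral curve of $u$ joining $Z_0$ to $Z_1$.}
\end{equation}
For a weight $F$, property (c) shows that $\rho_q^F$ converges in $C([0,1];L^1)$ to some $\rho^F$. We claim that
\begin{equation}\label{eq_law}
Y(t)_\#(F\PP)=\rho^F(t)\Leb^d\qquad\text{for all }t\in[0,1].
\end{equation}
If $t\notin\bigcap_qG_q$, this holds because $Y(t)=Y_q(t)$ and $t\notin G_q$ for all large $q$. Such times are dense and both sides are weakly continuous in $t$, so the claim follows.

\subsection{Proof of Theorem \ref{t_pde}}
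Let $F:=\rho_0(Z_0)\rho_1(Z_1)$ and $F_n:=\min\{F,n\}$. By \eqref{eq_law},
\[
\sup_t\|\rho^{F_n}(t)-\rho^{F_{n'}}(t)\|_{L^1}\leq\|F_n-F_{n'}\|_{L^1(\PP)}.
\]
Hence $\rho^{F_n}$ converges in $C([0,1];L^1)$ to a function $\rho\geq0$ with $\rho(t)\Leb^d=Y(t)_\#(F\PP)$. Since $Z_0$ and $Z_1$ are independent and uniform, $\rho(0)=\rho_0$ and $\rho(1)=\rho_1$. For $\psi\in C_c^\infty((0,1)\times\T^d)$, \eqref{eq_limit} gives
\[
\int_0^1\!\!\int_{\T^d}(\partial_t\psi+u\cdot\nabla\psi)\rho\,dx\,dt=\int_\Omega F\int_0^1\frac d{dt}\psi(t,Y(t))\,dt\,d\PP=0 .
\]
Thus $\rho$ solves \eqref{eq_continuity}. \qed

\subsection{Proof of Theorem \ref{t_main}}
The pair $(Z_0,Z_1)$ takes every value in $[0,1)^{2d}$, so (i) follows from \eqref{eq_limit}.

Let $\mathcal N\subset[0,1]\times\T^d$ be a negligible Borel set. We say that a curve $\gamma$ \emph{avoids} $\mathcal N$ if $(t,\gamma(t))\notin\mathcal N$ for a.e. $t$. By \eqref{eq_law} with $F=1$,
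\[
\int_\Omega\int_0^1\mathbf 1_{\mathcal N}(t,Y(t))\,dt\,d\PP=\int_{\mathcal N}\rho^1\,dx\,dt=0 .
\]
So $Y$ avoids $\mathcal N$ almost surely. Fubini's theorem on the product space $\Omega$ now shows that
\begin{equation}\label{eq_avoid}
\text{for a.e. $(x,y)$, some integral curve of $u$ joins $x$ to $y$ and avoids $\mathcal N$.}
\end{equation}
Taking $\mathcal N=\{u\neq v\}$ we obtain (ii). \qed

\section{Autonomous vector fields}

In this section $d\geq3$ and $m:=d-1$.

\subsection{Proof of Theorem \ref{t_aut}(ii)}
Let $f\in E\setminus L^{m,1}$. Then $\phi=f^*$ satisfies \eqref{eq_phi} in dimension $m\geq2$. We carry out the construction above on $\T^m$ with this $\phi$, extend $u=\sum_qw_q$ periodically in time, and set
\[
U(x,s):=2\,(u(s,x),1),\qquad(x,s)\in\T^m\times\T=\T^d .
\]
This field is continuous and divergence-free. Each $w_{q+1}$ is smooth on $\T^d$. Integrating in time the inequality between distribution functions in Proposition \ref{p_inductive}(a), we get $|D_{t,x}w_{q+1}|\preceq2^{-q}\phi$ on $\T^d$. Hence $DU\in E$.

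Let $s\in(-1,0]$. If $\gamma$ solves the ODE for $u$ on $[s,s+2]\supset[0,1]$, then $t\mapsto(\gamma(s+2t),s+2t)$ is an integral curve of $U$. By Peano's theorem on $[s,0]$ and $[1,s+2]$, and by \eqref{eq_limit} on $[0,1]$, we can prescribe both $\gamma(s)$ and $\gamma(1)$. So a continuum of integral curves of $U$ start at every point.

Now let $V$ be a Borel representative of $U$, and regard $\mathcal N=\{U\neq V\}$ as a time-periodic subset of $\R\times\T^m$. Let $\XX(t,x)$, $t\in\R$, be the regular Lagrangian flow of $u$. There is a Borel set $A\subset\T^m$ of full measure such that, for $x\in A$, the curve $\XX(\cdot,x)$ solves the ODE and avoids $\mathcal N$, and the conclusion of \eqref{eq_avoid} holds for a.e. $y$. Since $\XX(s,\cdot)$ preserves measure, a.e. point of $\T^d$ has the form $(\XX(s,x),s)$ with $x\in A$ and $s\in(-1,0]$. From such a point we follow $\XX(\cdot,x)$ up to time $0$, then a curve given by \eqref{eq_avoid} to a point $y\in A$, and then $\XX(\cdot-1,y)$. For a.e. $y$ this gives an integral curve of $V$, and different $y$ give different curves. \qed

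\subsection{Estimates on level sets}
From now on $u$ is as in Theorem \ref{t_aut}(i). Following Stein \cite{Ste}, we set
\[
g(z):=\sup_{0<r\leq1}r^{-d/m}\|Du\|_{L^{m,1}(B_r(z))}.
\]
For disjoint balls $B_i$, Minkowski's integral inequality gives $\sum_i\|Du\|^m_{L^{m,1}(B_i)}\leq\|Du\|^m_{L^{m,1}(\bigcup_iB_i)}$. By Vitali's covering lemma, $\Leb^d(\{g>\lambda\})\leq C\lambda^{-m}\|Du\|^m_{L^{m,1}}$ on $\T^d$. Since $m>1$, we conclude that $g\in L^1(\T^d)$.

The next lemma rests on a trace inequality for Riesz potentials of a known type (see \cite{MSZ,KK}), whose short proof we include. The supremum over the empty set is $0$.

\begin{lemma}\label{l_slice}
If $\Phi:\R^d\to\R$ is $L$-Lipschitz, $z\in\R^d$ and $0<r\leq1$, then
\[
\int_\R\ \sup_{B_r(z)\cap\{\Phi=c\}}|u-u(z)|\,dc\leq CLr^2g(z).
\]
In particular, $\Leb^1\big(\Phi(\{y\in B_r(z):|u(y)-u(z)|>\lambda\})\big)\leq CLr^2g(z)/\lambda$ for all $\lambda>0$.
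\end{lemma}

\begin{proof}
Let $B=B_r(z)$ and $P(y):=\int_B|Du(x)||x-y|^{-m}dx$. By Poincar\'e's inequality on a chain of balls shrinking to $y$, each $y\in B$ with $P(y)<\infty$ is a Lebesgue point, with Lebesgue value within $CP(y)$ of $u_B$. As $u$ is precise, $|u(y)-u_B|\leq CP(y)$ for \emph{every} $y\in B$. Since $\fint_{B_\varrho(z)}|Du|\leq Cg(z)$ for $\varrho\leq1$, we also have $P(z)\leq Crg(z)$. Thus
\begin{equation}\label{eq_pointwise}
|u(y)-u(z)|\leq CP(y)+Crg(z)\qquad\text{for all }y\in B .
\end{equation}

Let $c\mapsto y(c)\in B\cap\{\Phi=c\}$ be any measurable selection on the interval $\Phi(B)$, and let $\mu$ be the image of Lebesgue measure under it. Then $\mu$ has total mass at most $2Lr$, and gives mass at most $2L\varrho$ to any ball of radius $\varrho$. For measurable $A\subset B$ we deduce
\begin{align*}
\int\!\!\int_A\frac{dx\,d\mu(y)}{|x-y|^m}&=m\int_0^\infty(\Leb^d\otimes\mu)(\{(x,y):x\in A,\ |x-y|<\varrho\})\,\frac{d\varrho}{\varrho^{d}}\\
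&\leq CL\int_0^\infty\min\{r,\Leb^d(A)\varrho^{-m}\}\,d\varrho\leq CLr^{1-1/m}\Leb^d(A)^{1/m}.
\end{align*}
We take $A=B\cap\{|Du|>\lambda\}$ and integrate in $\lambda$. Since $d/m=1+1/m$, this gives $\int P\,d\mu\leq CLr^2g(z)$. By \eqref{eq_pointwise},
\[
\int_{\Phi(B)}|u(y(c))-u(z)|\,dc\leq CLr^2g(z).
\]
Let $H(c)$ be the supremum in the statement. Its superlevel sets are analytic, so it is measurable. By the Jankov--von Neumann selection theorem, for each $n$ we can choose $y(c)$ with $|u(y(c))-u(z)|\geq\frac12\min\{H(c),n\}$ for a.e. $c\in\Phi(B)$. Letting $n\to\infty$ proves the first claim. The second follows by Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{l_1d}
If $f\in AC([t_1,t_2])$ and $A\subset[t_1,t_2]$ is Borel, then
\[
f(t_2)-f(t_1)\leq\Leb^1(f(A))+\int_{[t_1,t_2]\setminus A}(f')^+\,dt .
\]
\end{lemma}

\begin{proof}
Recall that $\Leb^1(f(S))\leq\int_S|f'|$ for measurable $S$. In particular, the times at which $f'$ vanishes or does not exist have negligible image. So for a.e. $c$ with $f(t_1)<c<f(t_2)$ we have $f'>0$ at the first time at which $f=c$. Up to a null set, these values $c$ therefore lie in $f(A)\cup f(\{f'>0\}\setminus A)$.
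\end{proof}

\subsection{Good trajectories}
Let $\XX$ be the regular Lagrangian flow of $u$, considered for $t\in[-1,2]$.

\begin{lemma}\label{l_good}
For a.e. $x$ we have $g(x)<\infty$, and $X:=\XX(\cdot,x)$ is a $C^1$ curve with $g\circ X\in L^1(-1,2)$ and $X'(t)=u(X(t))$ for every $t$. Moreover, $X'$ vanishes either identically or nowhere.
\end{lemma}

\begin{proof}
Since $m\geq2$, we have $u\in W^{1,2}$, so $g+(1+|u|)M|Du|\in L^1(\T^d)$. The averages $u_r(y):=u_{B_r(y)}$ are $C^1$, satisfy $|Du_r|\leq M|Du|$, and converge to $u$ a.e. By the compression bound and Fubini's theorem, for a.e. $x$ the function $g+(1+|u|)M|Du|$ is integrable along $X$, and $u_r(X(t))\to u(X(t))$ for a.e. $t$. For such $x$,
\[
|u_r(X(t_2))-u_r(X(t_1))|\leq\int_{t_1}^{t_2}\big(|u|\,M|Du|\big)(X(t))\,dt .
\]
The functions $u_r\circ X$ are thus equicontinuous, and so they converge at every $t$ as $r\to0$. The limit is $u(X(t))$, because $u$ is precise. Hence $u\circ X$ is absolutely continuous and $|(u\circ X)'|\leq M|Du|(X)\,|u\circ X|$. This implies that $X$ is $C^1$, and Gronwall's lemma gives the last claim.
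\end{proof}

\subsection{Proof of Theorem \ref{t_aut}(i)}
Let $x$ and $X$ be as in Lemma \ref{l_good}, and let $\gamma$ be any integral curve starting at $x$. We lift both curves to $\R^d$ and show that they agree.

\medskip\noindent\emph{Case 1: $X'\equiv0$.} Then $u(x)=0$. Suppose that $f:=|\gamma-x|$ is not identically zero, and let $t_1$ be the left endpoint of a component of $\{f>0\}$. For small $r$, let $t_2$ be the first time after $t_1$ at which $f=r$. Then $t_2\to t_1$ as $r\to0$. Let
\[
A:=\{t\in[t_1,t_2]:|u(\gamma(t))|>\Lambda r\}.
\]
Lemma \ref{l_slice} on $B_{2r}(x)$ with $\Phi=|\cdot-x|$ gives $\Leb^1(f(A))\leq Crg(x)/\Lambda$. We fix $\Lambda$, independently of $r$, so that this is at most $r/2$. Lemma \ref{l_1d} then yields $r\leq r/2+\Lambda r(t_2-t_1)$, which is false for small $r$.

\medskip\noindent\emph{Case 2: $X'$ never vanishes.} It suffices to show that if $\gamma(t_0)=X(t_0)$ for some $t_0<1$, then $\gamma=X$ on a right neighbourhood of $t_0$. Periodicity plays no further role, and Lemma \ref{l_slice} is invariant under rigid motions and under multiplication of $u$ by a constant. After an affine change of time we may therefore assume $t_0=0$, $X(0)=0$ and $u(0)=e_d$. We write points as $(y,s)\in\R^m\times\R$, and $u=(\bar u,u_d)$.

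Let $\eps>0$ be a small dimensional constant, to be fixed below. By Lemma \ref{l_good}, near $t=0$ the curve $X$ parametrizes a $C^1$ graph $\Gamma(s)=(\psi(s),s)$, $|s|\leq s_0$. For $s_0\leq1$ small enough,
\begin{equation}\label{eq_graph}
|u(\Gamma(s))-e_d|\leq\frac14,\qquad\psi'(s)=\frac{\bar u(\Gamma(s))}{u_d(\Gamma(s))},\qquad|\psi'(s)|\leq\frac13,\qquad\int_{-s_0}^{s_0}g(\Gamma(s))\,ds\leq\eps .
\end{equation}
For $0<r<s_0/2$ we define a tube and its exceptional part by
\[
\mathcal T:=\{(y,s):|s|\leq s_0/2,\ |y-\psi(s)|\leq r\},\qquad\mathcal B:=\{z\in\mathcal T:|u(z)-e_d|>1/2\},
\]
and we set
\[
h(s):=\sup_{y:\,(y,s)\in\mathcal T}|u(y,s)-u(\Gamma(s))|.
\]
As in Lemma \ref{l_slice}, $h$ is measurable.

Cover $[-s_0/2,s_0/2]$ by disjoint intervals $S_i\subset[-s_0,s_0]$ of length $r$, and choose $z_i\in\Gamma(S_i)$ with $rg(z_i)\leq\int_{S_i}g\circ\Gamma$. Then $\sum_ir^2g(z_i)\leq\eps r$, and the part of $\mathcal T$ with $s\in S_i$ lies in $B_{2r}(z_i)$. For $s\in S_i$, the number $h(s)$ is at most twice the supremum of $|u-u(z_i)|$ on the slice of this ball at height $s$. On $\mathcal B$ we have $|u-u(z_i)|>1/4$. Applying the two parts of Lemma \ref{l_slice} and summing over $i$, we obtain
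\begin{equation}\label{eq_two}
\int_\R h\,ds\leq C\eps r,\qquad\Leb^1(\Phi(\mathcal B))\leq CL\eps r\quad\text{for every $L$-Lipschitz }\Phi .
\end{equation}
Extend $\psi$ by constants outside $[-s_0,s_0]$. We apply the second bound to the $5$-Lipschitz function
\[
\Phi(y,s):=|y-\psi(s)|-3\int_0^s\min\{h(\tau),1\}\,d\tau .
\]

Write $\gamma(t)=(y(t),s(t))$, and fix $t_*>0$, independent of $r$, such that $|s(t)|\leq s_0/2$ on $[0,t_*]$. Suppose that $|y-\psi(s)|$ reaches the value $r$ on $[0,t_*]$, and let $t_2$ be the first time at which it does. Then $\gamma([0,t_2])\subset\mathcal T$. For a.e. $t\in[0,t_2]$ with $\gamma(t)\notin\mathcal B$ we have $s'\geq1/2$ and $|u(\gamma)-u(\Gamma(s))|\leq\min\{h(s),1\}$. Since $\bar u-\psi'(s)u_d$ vanishes at $\Gamma(s)$, at these times
\[
|y'-\psi'(s)s'|=|\bar u(\gamma)-\psi'(s)u_d(\gamma)|\leq\tfrac43\min\{h(s),1\}\leq3\min\{h(s),1\}\,s' .
\]
Hence $(\Phi\circ\gamma)'\leq0$ a.e. outside $A:=\{t\in[0,t_2]:\gamma(t)\in\mathcal B\}$. Lemma \ref{l_1d} and \eqref{eq_two} give
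\[
r-C\eps r\leq\Phi(\gamma(t_2))-\Phi(\gamma(0))\leq\Leb^1(\Phi(\mathcal B))\leq C\eps r .
\]
We fix $\eps$ so small that this is impossible.

As $r$ is arbitrary, $\gamma(t)=\Gamma(s(t))$ on $[0,t_*]$. Consequently $s'=u_d(\Gamma(s))$ a.e., with $s(0)=0$. The function $u_d\circ\Gamma$ is continuous and positive, so separation of variables determines $s$. The last component of $X$ solves the same problem, and therefore $\gamma=X$ for small $t\geq0$. \qed

\section{Moduli of continuity}

\subsection{Proof of Theorem \ref{t_mod}(i)}
We use a local form of the inequality of Brezis and Wainger \cite{BW}. Let $v\in W^{1,d}(\T^d;\R^d)$ with $[v]_\omega<\infty$, and let $g_v:=(M|Dv|^d)^{1/d}$. The weak type $(1,1)$ bound for $M$ gives $\|g_v\|_{L^1}\leq C\|Dv\|_{L^d}$.

Let $r=|x-y|>0$ be so small that $r\leq1$ and $\omega^{-1}(r)\leq1/e$, and put $\delta:=\min\{r,\omega^{-1}(r)\}$. Then $|v(y)-v_{B_\delta(y)}|\leq[v]_\omega r$. Since $B_r(y)\subset B_{2r}(x)$, Poincar\'e's inequality gives $|v(x)-v_{B_r(y)}|\leq Crg_v(x)$. By H\"older's inequality,
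\begin{align*}
|v_{B_\delta(y)}-v_{B_r(y)}|&\leq\int_\delta^r\fint_{B_\varrho(y)}|Dv|\,dz\,d\varrho\leq C\int_{B_r(y)}\frac{|Dv(z)|\,dz}{\max\{\delta,|z-y|\}^{d-1}}\\
&\leq C\|Dv\|_{L^d(B_{2r}(x))}\Big(1+\log\frac r\delta\Big)^{1-1/d}.
\end{align*}
Adding the three bounds, we obtain
\[
|v(x)-v(y)|\leq C\big([v]_\omega+g_v(x)\big)\,r\,|\log\omega^{-1}(r)|^{1-1/d}.
\]

Let $\XX$ be the regular Lagrangian flow of $u$. By the compression bound, for a.e. $x$ the function $a(t):=[u(t,\cdot)]_\omega+g_{u(t,\cdot)}(\XX(t,x))$ is integrable. If $\gamma$ is an integral curve starting at such an $x$, then $f:=|\gamma-\XX(\cdot,x)|$ satisfies $|f'|\leq Caf|\log\omega^{-1}(f)|^{1-1/d}$ a.e. where $f$ is small and positive. Since $f(0)=0$, condition \eqref{eq_osgood} and Osgood's argument give $f\equiv0$. \qed

\subsection{Proof of Theorem \ref{t_mod}(ii)}
We follow Kumar's idea \cite{Kum} of sending the whole torus into a negligible set, with logarithmic building blocks. Here constants may depend on $\omega$.

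Let $L_n:=|\log\omega^{-1}(2^{-n})|$, which is increasing for large $n$. Since \eqref{eq_osgood} fails, $L_n^{1/d-1}$ is summable for large $n$, and so $L_n/n\to\infty$. If $n$ is large and $e^{-L_{n+1}}\leq\varrho\leq e^{-L_n}$, then $\sqrt\varrho\leq2^{-n-1}\leq\omega(\varrho)$. Hence $\sqrt\varrho\leq C\omega(\varrho)$ for all $\varrho\leq1$. For $n\geq n_0$, with $n_0$ large, set
\[
m_n:=\lfloor L_{\lfloor n/2\rfloor}/8\rfloor+dn,\qquad r_n:=4^{-m_n}.
\]
Then $2n\leq m_n\leq L_{\lfloor n/2\rfloor}/4$, and therefore
\begin{equation}\label{eq_radii}
\omega(r_n^2)\geq2^{-n/2},\qquad r_{n+1}\leq4^{-d}r_n,\qquad\sum_nm_n^{1/d-1}<\infty .
\end{equation}
Choose a summable sequence $\tau_n\geq n^{-2}$ with $m_n^{1/d-1}/\tau_n\to0$. Put $t_n:=\sum_{k>n}\tau_k$, and enlarge $n_0$ so that $t_{n_0}\leq1$.

Let $\mathcal C_n$ be the set of centres of the dyadic cubes of side $2^{-n}$ in $\T^d$. Its points are $c+2^{-n-1}\xi$, with $c\in\mathcal C_{n-1}$ and $\xi\in\{\pm1\}^d$. For $0<\lambda\leq2^{-n-1}$ the $2^{nd}$ balls $B_\lambda(c+\lambda\xi)$ lie in different cubes, so they are disjoint. We set $u=0$ for $t=0$ and for $t\geq t_{n_0}$. For $n>n_0$ and $t\in[t_n,t_{n-1}]$ we set
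\[
u(t,x):=\lambda'(t)\sum_{c\in\mathcal C_{n-1}}\ \sum_{\xi\in\{\pm1\}^d}W_\xi(x-c-\lambda(t)\xi).
\]
On each half $J$ of $[t_n,t_{n-1}]$, the function $\lambda$ is an affine function of $\vartheta_J$, and $W_\xi$ is built from \eqref{eq_V}:
\begin{itemize}
\item on the first half, $\lambda$ goes from $2^{-n-1}$ to $2^{-m_n}$, and $W_\xi=m_n^{-1}\sum_{k=m_n}^{2m_n-1}V_\xi(2^k\cdot)$;
\item on the second half, $\lambda$ goes from $2^{-m_n}$ to $2r_n$, and $W_\xi=V_\xi(2^{2m_n-1}\cdot)$.
\end{itemize}
In both cases $W_\xi$ is supported in $B_{\lambda(t)}$ and equals $\xi$ on $\overline B_{r_n}$. The norm $\|DW_\xi\|_{L^d}$ is at most $Cm_n^{1/d-1}$ in the first case and $C$ in the second. Thus $u$ is divergence-free and smooth for $t>0$, and on $[t_n,t_{n-1}]$
\[
\|Du(t,\cdot)\|_{L^d}\leq\frac C{\tau_n}\big(m_n^{1/d-1}+2^{n-m_n}\big),\qquad|u|+r_n|Du|\leq Cn^22^{-n}.
\]
Both bounds tend to $0$, so $u$ is continuous and belongs to $C([0,1];W^{1,d})$. For $\varrho=|x-y|$ the second bound gives
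\[
|u(t,x)-u(t,y)|\leq C2^{-n/2}\min\{1,\varrho/r_n\}.
\]
If $\varrho\geq r_n^2$, this is at most $C\omega(\varrho)$ by \eqref{eq_radii}. If $\varrho\leq r_n^2$, it is at most $C\sqrt\varrho\leq C\omega(\varrho)$. Hence $\sup_t[u(t,\cdot)]_\omega<\infty$.

Let $Q_n:=\mathcal C_n+\overline B_{r_n}$. For $|h|\leq r_n$, the flow from $t_n$ to $t_{n-1}$ sends $c+2^{-n-1}\xi+h$ to $c+2r_n\xi+h$. By \eqref{eq_radii} it maps $Q_n$ into $Q_{n-1}$. Given $x\in\T^d$, choose $c_n\in\mathcal C_n$ with $c_n\to x$, and consider the solutions of the ODE which are at $c_n$ at time $t_n$, extended as constants to $[0,t_n]$. By the Arzel\`a--Ascoli theorem, a subsequence converges to an integral curve $\gamma$ starting at $x$, with $\gamma(t_n)\in Q_n$ for all $n>n_0$. On the other hand, the regular Lagrangian flow satisfies
\[
\Leb^d(\{x:\XX(t_n,x)\in Q_n\})=\Leb^d(Q_n)\leq C2^{nd}r_n^d\to0 .
\]
Therefore $\gamma\neq\XX(\cdot,x)$ for a.e. $x$. \qed

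\begin{thebibliography}{BCDL21}

\bibitem[Amb04]{Amb} L. Ambrosio, \emph{Transport equation and Cauchy problem for BV vector fields}, Invent. Math. 158 (2004), 227--260.

\bibitem[BW80]{BW} H. Brezis and S. Wainger, \emph{A note on limiting cases of Sobolev embeddings and convolution inequalities}, Comm. Partial Differential Equations 5 (1980), 773--789.

\bibitem[BCDL21]{BCDL} E. Bru\`e, M. Colombo and C. De Lellis, \emph{Positive solutions of transport equations and classical nonuniqueness of characteristic curves}, Arch. Ration. Mech. Anal. 240 (2021), 1055--1090.

\bibitem[BCK24]{BCK} E. Bru\`e, M. Colombo and A. Kumar, \emph{Sharp nonuniqueness in the transport equation with Sobolev velocity field}, arXiv:2405.01670.

\bibitem[CC21]{CC} L. Caravenna and G. Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, Comm. Partial Differential Equations 46 (2021), 1488--1520.

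\bibitem[CP98]{CP} A. Cianchi and L. Pick, \emph{Sobolev embeddings into BMO, VMO, and $L_\infty$}, Ark. Mat. 36 (1998), 317--340.

\bibitem[CK26]{CK} R. Colombo and A. Kumar, \emph{Sharpness of the Osgood criterion for the continuity equation with divergence-free vector fields}, arXiv:2601.12096.

\bibitem[CS26]{CS} R. Colombo and M. Sorella, \emph{On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields}, arXiv:2612.02149.

\bibitem[DL89]{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem[GS21]{GS} V. Giri and M. Sorella, \emph{Non-uniqueness of integral curves for autonomous Hamiltonian vector fields}, arXiv:2108.05050.

\bibitem[Huy26]{Huy} L. Huysmans, \emph{The sharp well-posedness threshold for transport and applications to fluid equations}, arXiv:2612.05928.

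\bibitem[KK18]{KK} M. V. Korobkov and J. Kristensen, \emph{The trace theorem, the Luzin $N$- and Morse--Sard properties for the sharp case of Sobolev--Lorentz mappings}, J. Geom. Anal. 28 (2018), 2834--2856.

\bibitem[Kum24]{Kum} A. Kumar, \emph{Nonuniqueness of trajectories on a set of full measure for Sobolev vector fields}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2301.05185.

\bibitem[MSZ03]{MSZ} J. Mal\'y, D. Swanson and W. P. Ziemer, \emph{The co-area formula for Sobolev mappings}, Trans. Amer. Math. Soc. 355 (2003), 477--492.

\bibitem[MS18]{MS} S. Modena and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE 4 (2018), Paper No. 18.

\bibitem[PS23]{PS} J. Pitcho and M. Sorella, \emph{Almost everywhere nonuniqueness of integral curves for divergence-free Sobolev vector fields}, SIAM J. Math. Anal. 55 (2023); arXiv:2108.03194.

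\bibitem[Ste81]{Ste} E. M. Stein, \emph{Editor's note: the differentiability of functions in $\R^n$}, Ann. of Math. 113 (1981), 383--385.

\end{thebibliography}

\end{document}
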